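\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{corX}[thmX]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vd}{vd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\sO}{\mathcal{O}}
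\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}

\title[Duality beyond quasi-smoothness]{Coherent duality and virtual dimension beyond quasi-smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, the dualizing complex of \emph{any} homotopically finitely presented morphism between bounded noetherian derived schemes is a shifted line bundle.
The cotangent complex may have any amplitude, and the morphism need not have finite Tor-amplitude.
As an application, every local homomorphism of noetherian rings of finite Andr\'e--Quillen dimension is quasi-Gorenstein.
For classical schemes we also bound the virtual dimension by the degree of the dualizing complex, and we characterize quasi-complete intersections among such morphisms by one numerical equality.
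\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The derived enhancement of a moduli problem usually has a perfect cotangent complex: it is locally homotopically of finite presentation, or \emph{locally hfp}.
It is much less often \emph{quasi-smooth}, which means that this complex has Tor-amplitude $\le 1$.
Hekking, Khan and Rydh \cite{HKR} construct the deformation to the normal bundle, and prove that it is algebraic, with no condition on amplitude.
The application to coherent duality described in their introduction, namely the formula
\[
  f^!(\sO_Y) \simeq \det(\sL_{X/Y})[\vd(f)], \qquad \vd(f) := \rk \sL_{X/Y},
\]
nevertheless concerns quasi-smooth morphisms $f : X \to Y$.

In this paper we ask how much of this formula follows from perfectness alone.
The question has content even for classical schemes.
There, Quillen \cite{Qu} conjectured that a perfect cotangent complex has Tor-amplitude $\le 2$, and duality is known under that bound \cite{GS,AHS}.
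We will see that the invertibility of $f^!(\sO_Y)$ needs no bound on the amplitude.

\subsection{Coherent duality}

A derived scheme is \emph{bounded} if its structure sheaf locally has finitely many nonzero homotopy sheaves.
Classical schemes are bounded, and so are quasi-smooth derived schemes over them.

\begin{thmX}\label{thm:A}
Let $f : X \to Y$ be a locally hfp morphism between bounded, locally noetherian derived $\Q$-schemes.
Then:
\begin{enumerate}
\item The complex $\omega_f := f^!(\sO_Y)$ is locally isomorphic to a shift of $\sO_X$.
\item For a coherent complex $\sF$ on $Y$, the complex $f^*\sF$ is coherent if and only if $f^!\sF$ is.
In that case the canonical morphism $\omega_f \otimes f^*\sF \to f^!\sF$ is invertible.
\end{enumerate}
\end{thmX}

The shift is computed in Theorem~\ref{thm:local}, and it differs from $\vd(f)$ in general.

Since $f$ may have infinite Tor-amplitude, one cannot reduce Theorem~\ref{thm:A} to the fibres of $f$ by base change.
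We instead build $\sO_X$ from $\sO_Y$ by attaching finitely many cells.
Duality holds for a single cell of odd degree.
For a single cell $x$ of even degree it can fail, but there are two comparison maps between $f^*$ and $f^!$, going in opposite directions.
They come from the modules $\Q[x^{\pm1}]$ and $\Q[\partial_x^{\pm1}]$ over the Weyl algebra.
We show that for each even cell, one of the two maps induces an isomorphism on $\Ext$ groups from the residue field.
This weak form of duality passes through the intermediate rings, which may be unbounded, and it implies the strong form over the bounded ring $\sO_X$.

\subsection{Virtual dimension}

For classical schemes, the equality between the shift and the virtual dimension survives as an inequality.

\begin{thmX}\label{thm:B}
Let $f : X \to Y$ be a locally hfp morphism of classical, locally noetherian $\Q$-schemes.
Let $m$ be the locally constant function on $X$ such that $\omega_f$ is concentrated in homological degree $m$.
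Then $\vd(f) \le m$.

In particular, a surjection $R \to S$ of noetherian local $\Q$-algebras with perfect cotangent complex satisfies
\[
  -\rk \sL_{S/R} \;\ge\; \depth R - \depth S .
\]
\end{thmX}

The right-hand side is the grade of the kernel.
Thus, inside a Cohen--Macaulay scheme, the virtual codimension of a classical closed subscheme is at least its actual codimension.
The inequality of Theorem~\ref{thm:B} fails for derived schemes (Example~\ref{exam}).

\subsection{Applications}

\subsubsection{Gorenstein stacks}

The \emph{Bass numbers} of a bounded noetherian local derived ring $A$ with residue field $k$ are the dimensions of the spaces $\Ext^i_A(k,A)$.
The ring is \emph{Gorenstein} if their sum is $1$.
Up to a shift of the index, Bass numbers are local for the smooth topology, so they make sense on Artin stacks.

\begin{corX}\label{cor:C}
Let $f : X \to Y$ be a locally hfp morphism between bounded, locally noetherian derived Artin stacks over $\Q$.
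For every point $x$ of $X$, the Bass numbers of $X$ at $x$ and of $Y$ at $f(x)$ agree up to a shift.
In particular, $X$ is Gorenstein at $x$ if and only if $Y$ is Gorenstein at $f(x)$.
\end{corX}

For example, a bounded derived Artin stack that is locally hfp over a field of characteristic zero is Gorenstein.

\subsubsection{Homomorphisms of finite Andr\'e--Quillen dimension}

Let $\varphi : R \to S$ be a local homomorphism of classical noetherian local rings, and let $l$ be the residue field of $S$.
Choose a Cohen factorization $R \to R' \twoheadrightarrow \widehat S$, so that the first map is flat with regular closed fibre \cite{AFH}.
Following Avramov and Foxby \cite{AF}, one calls $\varphi$ \emph{quasi-Gorenstein} if $\mathbf{R}\!\Hom_{R'}(\widehat S,R')$ is a shift of $\widehat S$.
Such a map has finite Gorenstein dimension and preserves Bass numbers up to a shift.

\begin{corX}\label{cor:D}
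If the Andr\'e--Quillen homology $\pi_i(\sL_{S/R}\otimes_S l)$ vanishes for $i \gg 0$, then $\varphi$ is quasi-Gorenstein.
\end{corX}

There is no hypothesis on the characteristic here.
The new case is that of residue characteristic zero; the other follows from \cite{Sch,GS}.

For a surjection of $\Q$-algebras, Theorem~\ref{thm:A}(ii) says more.
If $M$ is a finitely generated $R$-module, then $\Tor^R_i(S,M)$ vanishes for large $i$ if and only if $\Ext^i_R(S,M)$ does.
In that case $\Ext^i_R(S,M) \cong \Tor^R_{g-i}(S,M)$ for all $i$, where $g = \depth R - \depth S$.

\subsubsection{Quasi-complete intersections}

A surjection of noetherian local rings is a \emph{quasi-complete intersection} if its cotangent complex has Tor-amplitude $\le 2$.
For a noetherian local ring $R$ with minimal Cohen presentation $\widehat R = Q/J$, put
\[
  \df(R) := \mu(J) - \pd_Q \widehat R,
\]
where $\mu$ is the minimal number of generators.
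If $R$ is Cohen--Macaulay, this is its complete intersection defect.

\begin{thmX}\label{thm:E}
Let $R \to S$ be a surjection of noetherian local $\Q$-algebras with perfect cotangent complex.
If it is a quasi-complete intersection, then $\df(S) = \df(R)$.
Otherwise $\df(S) \ge \df(R) + 2$.
\end{thmX}

Whether a given map satisfies the conclusion of Quillen's conjecture therefore depends only on two integers, one attached to the source and one to the target.
For instance, the conclusion holds if $R$ is Cohen--Macaulay and $\df(S) \le 2$.
Indeed, either $\df(R) \ge 1$ and Theorem~\ref{thm:E} applies, or $R$ is a complete intersection, a case settled in \cite{Av99}.

\subsection{Related works}

\subsubsection{Derived algebraic geometry}

Quasi-smooth morphisms are Gorenstein \cite{AG}, and the introduction of \cite{HKR} discusses the history of the determinant formula.
The complex $\omega_h$ also appears in the formula of \cite[\S 2]{HKR} for the cotangent complex of a Weil restriction along $h$.
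Quasi-Gorenstein morphisms of dg-algebras are studied in \cite{NSW}.

\subsubsection{Commutative algebra}

Garc\'ia and Soto \cite{GS} proved that quasi-complete intersections are quasi-Gorenstein.
Avramov, Henriques and \c{S}ega gave a second proof in \cite[Thm.~2.5]{AHS}.
For these maps, equality holds in Theorem~\ref{thm:B} by \cite[Lem.~1.2]{AHS}, and the first assertion of Theorem~\ref{thm:E} can also be extracted from that paper.

Quillen's conjecture was proved for maps of finite flat dimension by Avramov \cite{Av99}, and for algebra retracts in characteristic zero by Avramov and Iyengar \cite{AI}.
Sch\"urg \cite{Sch} proved it for local surjections of positive residue characteristic; his introduction describes related work of Turner and of Liu.

\subsubsection{Rational homotopy theory}

When $Y$ is a point, Theorem~\ref{thm:A}(i) is a homologically graded analogue of Halperin's theorem that elliptic spaces satisfy Poincar\'e duality \cite{Ha}; see also \cite{FHT}.
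Murillo \cite{Mu} proved a relative version for fibrations whose fibre has finite-dimensional rational homotopy, assuming that the projection is surjective on rational homotopy.
In our setting that assumption would exclude the cells we call \emph{cancelling}, which already occur for $k[\varepsilon]/(\varepsilon^2) \to k$.

Three of our tools come from topology.
We test duality against the residue field, as in \cite{FHT,DGI}.
The map $\alpha$ of \S\ref{ssec:even} is modelled on the norm map for a group action \cite{Kl}.
The filtration of \S\ref{ssec:odd} is a version of Halperin's odd spectral sequence \cite{Ha}.

\subsubsection{What is not proved here}

We do not identify the line bundle of Theorem~\ref{thm:A} with $\det(\sL_{X/Y})$ globally.
We do not know whether equality in Theorem~\ref{thm:B} forces Tor-amplitude $\le 2$.
Nothing below assumes or decides Quillen's conjecture in characteristic zero.

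\section{Conventions and notation}

\subsection{Derived rings and modules}

Except in Corollary~\ref{cor:D}, we work over $\Q$.
Derived rings are modelled by commutative dg-algebras (\emph{cdgas}) in homological degrees $\ge 0$.
From now on shifts are written $\Sigma^n$.
Tensor products and $\Hom$ are derived.
When we use them as actual complexes, the first argument is semi-free, so that the strict and derived constructions agree.

A module $M$ is \emph{bounded above} if $\pi_iM = 0$ for $i \gg 0$, and \emph{bounded below} if $\pi_iM = 0$ for $i \ll 0$.
We always represent a bounded below module by a dg-module that vanishes in sufficiently negative degrees.
A derived ring $A$ is \emph{local} if $\pi_0A$ is.
It is \emph{noetherian} if $\pi_0A$ is noetherian and every $\pi_iA$ is finitely generated over it.
A module is \emph{coherent} if it is bounded and has finitely generated homotopy groups.

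For a closed immersion $i : \Spec S \to \Spec R$ we have $i^! = \Hom_R(S,-)$.
For the projection $p : \mathbf{A}^r_Y \to Y$ we have $p^! = \Sigma^r p^*$.
Every morphism $f$ that we consider is locally of the form $p \circ i$, and then $f^! = i^!p^!$.
All our statements about $f^!$ are local, and this description is all that we use.

\subsection{\texorpdfstring{$k$}{k}-equivalences}

Let $A$ be a noetherian local derived ring with residue field $k$.
We write $K_A$ for the Koszul complex on a finite set of generators of the maximal ideal $\fm \subseteq \pi_0A$.
A map of $A$-modules is a \emph{$k$-equivalence} if $\Hom_A(k,-)$ takes it to an isomorphism.
We write $\Loc_A(k)$ for the smallest class of $A$-modules that contains $k$ and is closed under shifts and colimits.
A $k$-equivalence between objects of $\Loc_A(k)$ is invertible.

\begin{lem}\label{lem:basic}\leavevmode
\begin{enumerate}
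\item If $A \to B$ is surjective on $\pi_0$ and $B \ne 0$, then
\[ \Hom_B(k,\Hom_A(B,M)) \simeq \Hom_A(k,M). \]
In particular, $\Hom_A(B,-)$ preserves $k$-equivalences.
\item If $A$ is bounded, then $K_A \otimes_A -$ inverts $k$-equivalences, and $k \otimes_A M = 0$ implies $K_A \otimes_A M = 0$.
\item If $M$ has finitely generated homotopy groups and $\pi_i(K_A \otimes_A M) = 0$, then $\pi_iM = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is adjunction.
If $A$ is bounded, then $\pi_*K_A$ has finite length, so $K_A$ is a finite extension of shifts of $k$.
It is also perfect and self-dual up to a shift, and (ii) follows.
For (iii), let $a \in \fm$.
Then $\pi_iM/a\pi_iM$ embeds into $\pi_i$ of the cone of $a : M \to M$.
Apply Nakayama's lemma and induct on the number of generators.
\end{proof}

\subsection{Cell presentations}\label{ssec:cells}

Let $A$ be a cdga and $z$ a cycle of degree $n-1 \ge 0$.
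We write $A[x]$ for the free graded-commutative $A$-algebra on a variable $x$ of degree $n$, with $dx = z$, and we call $x$ a \emph{cell}.
A \emph{cell presentation} of $R \to S$ is a sequence
\[
  R = A_0 \subset A_1 \subset \cdots \subset A_N \xrightarrow{\ \sim\ } S, \qquad A_i = A_{i-1}[x_i].
\]
By a result of Lurie, every hfp map of local derived rings that is surjective on $\pi_0$ has a cell presentation \cite[Thm.~5.4, Rem.~5.5]{HKR}.
If $R$ is noetherian, then each $A_i$ is noetherian and local, with the same residue field $k$.
It need not be bounded, even when $R$ and $S$ are.

If $R$ and $S$ are classical noetherian local rings, the presentation can be chosen \emph{minimal} \cite[\S 7.2]{Av98}.
This means that $A_0$ is the ring $R$ itself, that the degrees of the $x_i$ are nondecreasing, and that the complex $\sL_{A_i/R} \otimes_{A_i} k = kx_1 \oplus \cdots \oplus kx_i$ has zero differential for every $i$.

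\section{Attaching one cell}

In this section $A$ is a noetherian local cdga with residue field $k$, not necessarily bounded.
We fix a cell $x$ of degree $n$ and put $B = A[x]$ and $z = dx$.
If $n = 1$, we assume that $z$ vanishes in $k$.

\subsection{Odd cells}

Suppose that $n$ is odd, so that $B = A \oplus Ax$.
Taking the coefficient of $x$ gives a map of dg-modules $B \to \Sigma^nA$, whose adjoint $B \to \Sigma^n\Hom_A(B,A)$ is bijective.
Hence for every dg $A$-module $M$ there is an isomorphism of dg $B$-modules
\begin{equation}\label{eq:odd}
  \Hom_A(B,M) \cong \Sigma^{-n} B \otimes_A M .
\end{equation}

\subsection{Even cells: two comparison maps}\label{ssec:even}

Suppose that $n$ is even.
Consider the Weyl algebra $\Q\langle x,\partial\rangle$, where $\partial x - x\partial = 1$ and $\partial$ has degree $-n$.
Let $V$ be a graded module over it and $M$ a dg $A$-module.
Then $M \otimes_\Q V$ is a dg $B$-module, with $x$ acting on $V$ and with differential
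\begin{equation}\label{eq:d}
  d(m \otimes v) = dm \otimes v + zm \otimes \partial v .
\end{equation}
For $V = \Q[x]$ we recover $B \otimes_A M$.

We will use the modules $\Q[x^{\pm1}]$ and $\Q[\partial] \subset \Q[\partial^{\pm1}]$, where $x \cdot \partial^j = -j\partial^{j-1}$.
Formula \eqref{eq:d} extends to formal series, and so defines dg $B$-modules
\[
  M(\!(x^{-1})\!), \qquad M[\![\partial]\!] \subset M(\!(\partial)\!).
\]
Their elements are the homogeneous Laurent series in $x^{-1}$, power series in $\partial$, and Laurent series in $\partial$, respectively, with coefficients in $M$.

The constant term $M[\![\partial]\!] \to M$ is a map of dg $A$-modules.
Its adjoint sends $\sum_j m_j\partial^j$ to the $A$-linear map $x^j \mapsto (-1)^j j!\, m_j$.
As we are in characteristic zero, it is an isomorphism
\[ M[\![\partial]\!] \cong \Hom_A(B,M). \]

The quotient $\Q[\partial^{\pm1}]/\Q[\partial]$ is a copy of $\Q[x]$, generated by $\partial^{-1}$ in degree $n$.
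Similarly, $\Q[x^{\pm1}]/\Q[x]$ is a copy of $\Q[\partial]$, generated by $x^{-1}$ in degree $-n$.
We obtain exact sequences of dg $B$-modules
\begin{align}
  0 \to \Hom_A(B,M) \to M(\!(\partial)\!) &\to \Sigma^n B \otimes_A M \to 0, \label{eq:ses1}\\
  0 \to B \otimes_A M \to M(\!(x^{-1})\!) &\to \Sigma^{-n}\Hom_A(B,M) \to 0. \label{eq:ses2}
\end{align}
We denote their connecting maps by
\begin{align*}
  \alpha &: \Sigma^{n-1} B \otimes_A M \to \Hom_A(B,M), \\
  \beta &: \Hom_A(B,M) \to \Sigma^{n+1} B \otimes_A M .
\end{align*}
The negative powers of $\partial$ split \eqref{eq:ses1} as a sequence of graded $B$-modules.
So $\alpha$ is an actual map of dg-modules, given up to sign by
\begin{equation}\label{eq:alpha}
  \alpha = z \cdot \alpha', \qquad \alpha'\Big(\sum_{j\ge0} m_jx^j\Big) = m_0\partial^0 .
\end{equation}
The map $\alpha'$ is linear over the graded ring $B$, although it is not a chain map.

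\subsection{Cancelling and surviving cells}

We continue to assume that $n$ is even.
The element $x \otimes 1 - 1 \otimes x$ is a cycle in $B \otimes_A B$.
Let
\[ \bar x \in \pi_n(k \otimes_A k) \]
be its image.
Equivalently, $\bar x$ is the image of $x$ under the map $k[x] = B \otimes_A k \to k \otimes_A k$.

\begin{defn}
The even cell $x$ is \emph{cancelling} if $\bar x \ne 0$, and \emph{surviving} if $\bar x = 0$.
\end{defn}

The terminology refers to the effect of the cell on cotangent complexes:

\begin{lem}\label{lem:cot}
The cell $x$ is cancelling if and only if the map
\[ \Sigma^nk = \sL_{B/A} \otimes_B k \to \sL_{k/A} \]
is nonzero.
\end{lem}

\begin{proof}
The graded ring $H = \pi_*(k \otimes_A k)$ is a connected commutative Hopf algebra over $k$.
The element $\bar x$ is primitive, by the cocycle identity for $x \otimes 1 - 1 \otimes x$.
In characteristic zero such a Hopf algebra is free as a graded-commutative algebra, and its primitives inject into its indecomposables \cite[Prop.~4.17, Thm.~7.5]{MM}.
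By freeness, $k \otimes_A k$ is equivalent to the cdga $H$ with zero differential.
By base change, $\pi_*\sL_{k/A}$ is then the space of indecomposables of $H$.
The map in the statement sends the generator to the class of $\bar x$.
\end{proof}

\begin{lem}\label{lem:N}
If $x$ is cancelling, there is a map of $A$-modules $\xi : k \to \Sigma^nk$ whose fibre $T$ satisfies $B \otimes_A T \simeq k$ as a $B$-module.
\end{lem}

\begin{proof}
Choose a $k$-linear map $k \otimes_A k \to \Sigma^nk$ that does not vanish on $\bar x$, and let $\xi$ be its adjoint.
The only nonzero homotopy groups of $T$ are $\pi_0T = k$ and $\pi_{n-1}T = k$.

Let $B' = A \oplus Ax \subset B$ be the cone of $z$.
The composite of the augmentation $B' \to k$ with $\xi$ is nonzero, so the augmentation does not lift to $T$.
Suppose that $z$ annihilates $1 \in \pi_0T$.
Then $1 : A \to T$ extends to $B'$.
This extension is a lift, because a map $B' \to k$ is determined up to homotopy by its restriction to $A$.
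This contradiction shows that $z : \pi_0T \to \pi_{n-1}T$ is bijective.

Now filter $B \otimes_A T$ by the degree in $x$.
The first page of the spectral sequence is $\pi_*T \otimes_\Q \Q[x]$ with differential $z\partial$.
This is the de Rham complex of $k[x]$, whose homology is $k$ in degree zero.
\end{proof}

\begin{lem}\label{lem:loc}
If $x$ is odd or cancelling, then $B \otimes_A -$ sends $\Loc_A(k)$ into $\Loc_B(k)$.
\end{lem}

\begin{proof}
We must show that $B \otimes_A k$ lies in $\Loc_B(k)$.
For odd $x$ it is an extension of two shifts of $k$.
For cancelling $x$, the colimit of $k \to \Sigma^nk \to \Sigma^{2n}k \to \cdots$ along $\xi$ is zero, so $k \simeq \varinjlim_j \Fib(\xi^j)$.
Each $\Fib(\xi^j)$ is a finite extension of shifts of $T$, and Lemma~\ref{lem:N} applies.
\end{proof}

\subsection{Duality up to \texorpdfstring{$k$}{k}-equivalence}

\begin{prop}\label{prop:cell}
Let $x$ be an even cell and $M$ a bounded below $A$-module.
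\begin{enumerate}
\item If $x$ is surviving, then $\beta$ is a $k$-equivalence of $B$-modules.
\item If $x$ is cancelling and $\Hom_B(k, B \otimes_A M)$ is bounded above, then $\alpha$ is a $k$-equivalence of $B$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By \eqref{eq:ses2}, we must show that
\[ G(M) := \Hom_B\big(k, M(\!(x^{-1})\!)\big) \]
vanishes.
The functor $M \mapsto M(\!(x^{-1})\!)$ preserves short exact sequences.
It also preserves acyclicity.
Indeed, $M(\!(x^{-1})\!)$ is the union of the subcomplexes $\prod_{j \le j_0} Mx^j$, and each of these is the limit of a tower of surjections between finite extensions of shifts of $M$.
Thus $G$ is an exact functor.

The ideal $\fm$ annihilates $\pi_*G(M)$.
Hence $G(M)$ vanishes if $G(K_A \otimes_A M)$ does, and we may assume that $\fm$ annihilates $\pi_*M$.
Since $M$ vanishes in sufficiently negative degrees, the degree $i$ part of $M(\!(x^{-1})\!)$ is the full product $\prod_{j \in \mathbf{Z}} M_{i-nj}\,x^j$.
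So $M(\!(x^{-1})\!)$ is the limit of the tower of surjections formed by the modules $(\tau_{\le a}M)(\!(x^{-1})\!)$.
It follows that $G(M) \simeq \varprojlim_a G(\tau_{\le a}M)$.
We are reduced to the case where $M$ is a $k$-vector space placed in one degree.

In that case $M(\!(x^{-1})\!) = M[x^{\pm1}]$ is a module over $k[x] = B \otimes_A k$, on which $x$ is invertible.
As $k \otimes_B k[x] \simeq k \otimes_A k$, we get
\[
  G(M) \simeq \Hom_{k[x^{\pm1}]}\big((k \otimes_A k)[\bar x^{-1}],\, M[x^{\pm1}]\big).
\]
This vanishes because $\bar x = 0$.

(ii) By \eqref{eq:ses1}, we must show that $\Hom_B(k,M(\!(\partial)\!))$ vanishes.
Lemma~\ref{lem:N} gives $\Hom_B(k,-) \simeq \Hom_A(T,-)$, so only the $A$-module structure of $M(\!(\partial)\!)$ matters.
Multiplication by $\partial$ on $M(\!(\partial)\!)$ is bijective, is $A$-linear, and commutes with the differential.
By \eqref{eq:ses1}, it gives isomorphisms of dg $A$-modules
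\[
  M(\!(\partial)\!)\big/\partial^{j+1}M[\![\partial]\!] \;\cong\; \Sigma^{-nj} B \otimes_A M \qquad (j \ge 0).
\]
These quotients form a tower of surjections with limit $M(\!(\partial)\!)$.
Therefore
\[
  \Hom_B\big(k,M(\!(\partial)\!)\big) \simeq \varprojlim_j\, \Sigma^{-nj}\Hom_B(k,B \otimes_A M).
\]
By hypothesis, any fixed homotopy group of the $j$th term vanishes for large $j$.
So the limit is zero.
\end{proof}

\section{Coherent duality}

\subsection{Statement}

For a cell $x$ of degree $n$, put
\[
  w(x) :=
  \begin{cases}
    -n & \text{if $x$ is odd},\\
    n-1 & \text{if $x$ is cancelling},\\
    n+1 & \text{if $x$ is surviving}.
  \end{cases}
\]
In a cell presentation, the type of $x_i$ is taken relative to $A_{i-1}$.
We will deduce Theorem~\ref{thm:A} from the following local statement.

\begin{thm}\label{thm:local}
Let $R \to S$ be a map of bounded noetherian local derived $\Q$-algebras.
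Suppose given a cell presentation with cells $x_1,\dots,x_N$, and put $m = \sum_i w(x_i)$.
Then:
\begin{enumerate}
\item The $S$-module $\omega := \Hom_R(S,R)$ is isomorphic to $\Sigma^mS$.
\item For a coherent $R$-module $F$, the module $S \otimes_R F$ is bounded if and only if $\Hom_R(S,F)$ is.
In that case $\omega \otimes_R F \to \Hom_R(S,F)$ is invertible.
\end{enumerate}
\end{thm}

\begin{exam}\label{exam}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item The map $k[\varepsilon]/(\varepsilon^2) \to k$, with $\varepsilon$ in degree $0$, has a cell of degree $1$ and a cancelling cell of degree $2$.
Thus $m = 0$.
For $F = k$ the two modules in Theorem~\ref{thm:local}(ii) are unbounded in opposite directions, so the condition on $F$ is needed.
\item The map $k \to k[x]/(x^2)$, with $x$ in degree $2$, has a surviving cell of degree $2$ and a cell of degree $5$.
Thus $m = -2$, whereas the virtual dimension is $0$.
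\item For $k \to k[x]$, with $x$ in degree $2$, the module $\omega$ is not invertible.
So the boundedness of $S$ is needed.
\end{enumerate}
\end{exam}

\subsection{Induction on the cells}

Let $R = A_0 \subset \cdots \subset A_N$ be a sequence of cell attachments between noetherian local cdgas, none of which is assumed bounded.
For a bounded below $R$-module $M$, consider the $A_N$-modules
\[
  \Phi_i(M) := \Hom_{A_i}(A_N, A_i \otimes_R M) \qquad (0 \le i \le N).
\]
They interpolate between $\Phi_0(M) = \Hom_R(A_N,M)$ and $\Phi_N(M) = A_N \otimes_R M$.

Let $n$ be the degree of $x_i$.
Form \eqref{eq:odd}, $\alpha$ or $\beta$ for the $A_{i-1}$-module $A_{i-1} \otimes_R M$, and apply $\Hom_{A_i}(A_N,-)$.
This gives
\begin{equation}\label{eq:zigzag}
\begin{aligned}
  \Phi_{i-1}(M) &\cong \Sigma^{-n}\Phi_i(M) && \text{if $x_i$ is odd},\\
  \Phi_{i-1}(M) &\leftarrow \Sigma^{n-1}\Phi_i(M) && \text{if $x_i$ is cancelling},\\
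  \Phi_{i-1}(M) &\to \Sigma^{n+1}\Phi_i(M) && \text{if $x_i$ is surviving}.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:tower}
Suppose that $\Hom_{A_N}(k,A_N \otimes_R M)$ is bounded above; this holds if $A_N \otimes_R M$ is bounded.
Then $\Hom_{A_i}(k,A_i \otimes_R M)$ is bounded above for every $i$, and all the maps \eqref{eq:zigzag} are $k$-equivalences.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:basic}(i), we have
\[ \Hom_{A_N}(k,\Phi_i(M)) \simeq \Hom_{A_i}(k,A_i \otimes_R M). \]
We argue by descending induction on $i$.
Suppose that this module is bounded above for some $i \ge 1$.
By Proposition~\ref{prop:cell} and Lemma~\ref{lem:basic}(i), the map \eqref{eq:zigzag} attached to $x_i$ is a $k$-equivalence.
The module for $i-1$ is then a shift of the module for $i$, so it is bounded above as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Let $M$ be a bounded below $R$-module such that $S \otimes_R M$ is bounded.
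By Proposition~\ref{prop:tower} and Lemma~\ref{lem:basic}(ii),
\begin{equation}\label{eq:key}
  K_S \otimes_S \Hom_R(S,M) \simeq \Sigma^m K_S \otimes_R M .
\end{equation}
The $R$-module $S$ is pseudo-coherent.
So for coherent $F$, the module $\Hom_R(S,F)$ is bounded above, and both it and $S \otimes_R F$ have finitely generated homotopy groups.

(i) Take $M = R$ in \eqref{eq:key}.
Lemma~\ref{lem:basic}(iii) shows that $\omega$ is coherent.
Tensoring \eqref{eq:key} with $k$ gives
\[
  (k \otimes_S K_S) \otimes_k (k \otimes_S \omega) \simeq \Sigma^m k \otimes_S K_S .
\]
The graded vector space $\pi_*(k \otimes_S K_S)$ is finite-dimensional and nonzero.
Hence $k \otimes_S \omega \simeq \Sigma^mk$, and $\omega \simeq \Sigma^mS$ by Nakayama's lemma.

(ii) Suppose that $S \otimes_R F$ is bounded.
Given an integer $j$, choose a map $P \to F$ from a perfect $R$-module, with $j$-connective cofibre $F'$.
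Then $F'$ is coherent and $S \otimes_R F'$ is bounded.
By \eqref{eq:key} and Lemma~\ref{lem:basic}(iii), the module $\Hom_R(S,F')$ is $(j+m)$-connective.
By (i), so is $\omega \otimes_R F'$.

The transformation $\omega \otimes_R (-) \to \Hom_R(S,-)$ is invertible on $P$.
Its cofibre on $F$ is therefore the same as its cofibre on $F'$, which is $(j+m)$-connective.
As $j$ is arbitrary, the transformation is invertible on $F$.
In particular, $\Hom_R(S,F)$ is bounded.

Conversely, suppose that $\Hom_R(S,F)$ is bounded, and write $(-)^\vee = \Hom_\Q(-,\Q)$.
Since $S$ is pseudo-coherent and $F$ is bounded, we have $S \otimes_R F^\vee \simeq \Hom_R(S,F)^\vee$, which is bounded.
So \eqref{eq:key} applies to $M = F^\vee$, and it shows that $K_S \otimes_S (S \otimes_R F)^\vee$ is bounded.
By the self-duality of $K_S$, the module $K_S \otimes_R F$ is bounded.
Lemma~\ref{lem:basic}(iii) now shows that $S \otimes_R F$ is bounded.
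\qed

\subsection{Proof of Theorem~\ref{thm:A}}

Factoring $f$ locally through an affine space over $Y$, we may assume that it is an hfp closed immersion of affine derived schemes.
For coherent $\sF$, the complex $f^!\sF$ is bounded above, has coherent homotopy sheaves, and commutes with localization.
By Theorem~\ref{thm:local}(i), the stalk of $\omega_f$ at a point $y \in X$ is $\Sigma^{m(y)}\sO_{X,y}$ for some integer $m(y)$.

Fix $x \in X$ and put $m = m(x)$.
Extend the isomorphism at $x$ to a map $u : \Sigma^m\sO_X \to \omega_f$ on a neighbourhood of $x$.
Both complexes are bounded above, so after shrinking we may assume that $\pi_i(u)$ is bijective for all $i \ge m$.
Comparing the highest nonzero homotopy groups of the stalks gives $m(y) = m$ throughout the neighbourhood.
Thus $u$ is invertible, which proves (i).

If $f^*\sF$ or $f^!\sF$ is coherent, then $\omega_f \otimes f^*\sF \to f^!\sF$ is invertible on every stalk by Theorem~\ref{thm:local}(ii).
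Together with (i), this proves (ii).
\qed

\subsection{Proof of the corollaries}

In the situation of Theorem~\ref{thm:local}, Lemma~\ref{lem:basic}(i) gives
\begin{equation}\label{eq:bass}
  \Hom_R(k,R) \simeq \Sigma^m \Hom_S(k,S).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $A \to A'$ be a flat local map of bounded noetherian local derived rings, with residue fields $k$ and $k'$.
Suppose that its closed fibre $F$ is regular of dimension $r$.
By adjunction and flat base change,
\[
  \Hom_{A'}(k',A') \simeq \Hom_F\big(k', \Hom_A(k,A) \otimes_k F\big) \simeq \Sigma^{-r}\Hom_A(k,A) \otimes_k k' .
\]
So smooth morphisms preserve Bass numbers up to a shift.
After passing to smooth affine charts and factoring through an affine space, we may assume that $f$ is an hfp closed immersion.
Then \eqref{eq:bass} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
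In degrees $\ge 2$, the maps $R \to S$ and $R' \to \widehat S$ have the same Andr\'e--Quillen homology with coefficients in $l$ \cite[Lem.~1.7]{Av99}.
So the surjection $R' \to \widehat S$ has perfect cotangent complex and is hfp.
If $l$ has characteristic zero, apply Theorem~\ref{thm:local}(i).
Otherwise this surjection is a quasi-complete intersection by \cite[Main Theorem]{Sch}, and hence is quasi-Gorenstein by \cite[Thm.~2.5]{AHS}.
\end{proof}

\section{Virtual dimension}

\subsection{Setting}\label{ssec:setting}

In this section and the next, $R \to S = R/I$ is a surjection of classical noetherian local $\Q$-algebras with perfect cotangent complex.
We fix a minimal cell presentation and put $A = A_N$.
By Theorem~\ref{thm:local}(i) and \eqref{eq:bass}, the integer $g := -m$ is the grade of $I$, and
\[ g = \depth R - \depth S . \]

Let $\lambda : kx_1 \oplus \cdots \oplus kx_N \to \pi_*\sL_{k/R}$ be induced by $\sL_{S/R} \otimes_S k \to \sL_{k/R}$.
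Lemma~\ref{lem:cot} and the transitivity sequence of $R \to A_{i-1} \to k$ show that, for an even cell $x_i$,
\begin{equation}\label{eq:lambda}
  x_i \text{ is cancelling} \iff \lambda(x_i) \notin k\lambda(x_1) + \cdots + k\lambda(x_{i-1}).
\end{equation}

As a graded ring, $A = P \otimes_\Q \Lambda$.
Here $P$ is the polynomial ring over $R$ on the even cells, and $\Lambda$ is the exterior algebra on the odd cells.
Put $P_i = P \cap A_i$, and let $\fo \subset A$ be the ideal generated by the odd cells.
It is nilpotent, and it is not a dg-ideal in general.
Since $R$ is classical, $\fo$ contains every element of odd degree.

For an odd cell $x$, let $s_x \in P = A/\fo$ be the class of $dx$.
We write $s$ for the sequence of these elements.
The ideal $(s) \subseteq P$ contains $I$.

\subsection{The zero locus of \texorpdfstring{$s$}{s}}

Let $\bar k$ be an algebraic closure of $k$.
Let $Z$ be the set of ring homomorphisms $\phi : P \to \bar k$ that extend $R \to k \subseteq \bar k$ and vanish on $s$.

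\begin{lem}\label{lem:unique}
Let $x_i$ be a surviving cell.
If $\phi,\phi' \in Z$ agree on $P_{i-1}$, then $\phi(x_i) = \phi'(x_i)$.
\end{lem}

\begin{proof}
Let $E = \bar k[u^{\pm1}]$, with $u$ in degree $2$ and zero differential.
A point $\phi \in Z$ defines a map of commutative dg-algebras $A \to E$.
It sends the odd cells to zero, and an even cell $x$ of degree $2j$ to $\phi(x)u^j$.
This map kills $\fm$, so $K_A \otimes_A E \ne 0$.
Since $A \simeq S$ is bounded, Lemma~\ref{lem:basic}(ii) gives $k \otimes_A E \ne 0$.
This algebra receives a map from $k \otimes_{A_i} E$, which is therefore nonzero as well.
The same holds for $\phi'$.
As $E$ is a graded field, the algebra
\[
  (k \otimes_{A_i,\phi} E) \otimes_E (E \otimes_{\phi',A_i} k)
  \;\simeq\;
  (k \otimes_{A_{i-1}} k) \otimes_{A_i \otimes_{A_{i-1}} A_i} E
\]
is nonzero.

Consider the image of the cycle $x_i \otimes 1 - 1 \otimes x_i$ in this algebra.
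On the one hand, it is the image of $\bar x_i = 0$.
On the other hand, it is $\phi(x_i) - \phi'(x_i)$ times a power of the unit $u$.
The claim follows.
\end{proof}

\begin{lem}\label{lem:graph}
Suppose that $S$ is artinian.
For every surviving cell $x_i$ there is an element $p \in P_{i-1}$, of the same degree as $x_i$, such that a power of $x_i - p$ lies in $(s)$.
\end{lem}

\begin{proof}
Let $Y$ be the set of cancelling cells.
As in the proof of Lemma~\ref{lem:cot}, the algebra $k \otimes_R k$ is equivalent to a free graded-commutative algebra $H$ with zero differential and with indecomposables $\pi_*\sL_{k/R}$.
The map $S \otimes_R k \to k \otimes_R k$ is thus represented by a map of cdgas $\iota : A \otimes_R k \to H$, which induces $\lambda$ on indecomposables.
By \eqref{eq:lambda}, the elements $\iota(y)$ for $y \in Y$ are part of a system of free generators of $H$.
Setting the other generators to zero gives a map of cdgas
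\[ \rho : A \otimes_R k \to k[Y], \qquad \rho(y) = y \quad (y \in Y). \]
Its target is evenly graded, so $\rho$ kills the odd cells and $s$.
Hence every choice of values in $\bar k$ for the cells in $Y$ extends, through $\rho$, to a point of $Z$.

Let $\bar p$ be obtained from $\rho(x_i)$ by setting $x_j = 0$ for all $x_j \in Y$ with $j > i$.
Let $p \in P_{i-1}$ be a homogeneous lift of $\bar p$.
Given $\phi \in Z$, use $\rho$ to define $\phi' \in Z$ by the values
\[
  \phi'(x_j) = \phi(x_j) \quad (x_j \in Y,\ j<i), \qquad \phi'(x_j) = 0 \quad (x_j \in Y,\ j>i).
\]
By Lemma~\ref{lem:unique} and induction, $\phi$ and $\phi'$ agree on $P_i$.
Thus $\phi(x_i) = \phi'(x_i) = \phi(p)$, so $x_i - p$ vanishes on $Z$.
Since $(s)$ contains the $\fm$-primary ideal $I$, the Nullstellensatz gives the result.
\end{proof}

\subsection{The odd filtration}\label{ssec:odd}

For a $P$-module $V$, let $H_j(s;V)$ denote the Koszul homology of $s$ with coefficients in $V$.

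\begin{lem}\label{lem:filt}
Let $W$ be a dg $A$-module whose underlying graded module is $\Lambda \otimes_\Q V$ for a graded $P$-module $V$.
Suppose that $H_j(s;V) = 0$ for all $j \ge q$.
Then every cycle in $\fo^qW$ is the boundary of an element of $\fo^{q+1}W$.
\end{lem}

\begin{proof}
By the Leibniz rule, $d$ sends $\fo^jW$ into $\fo^{j-1}W$.
The induced map $\Lambda^j \otimes V \to \Lambda^{j-1} \otimes V$ on graded pieces is the Koszul differential of $s$.
Let $c \in \fo^jW$ be a cycle with $j \ge q$.
Its leading term is a Koszul cycle, hence a Koszul boundary.
So there is $e \in \fo^{j+1}W$ with $c - de \in \fo^{j+1}W$.
Repeat this with $c - de$.
The process stops because $\fo$ is nilpotent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

For the projection from $\mathbf{A}^r_Y$, both $m$ and $\vd$ equal $r$.
We may therefore assume that $f$ is a closed immersion.
Both functions are locally constant, so it is enough to compare them at a generic point of $X$.
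We are thus in the setting of \S\ref{ssec:setting}, with $S$ artinian.
Let $a$ be the number of even cells and $b$ the number of odd cells.
Then $\vd(f) = a - b$, and we must show that $a \le b - g$.

Put $\Phi_i = \Phi_i(R) = \Hom_{A_i}(A,A_i)$.
As $S$ is a finite extension of copies of $k$, every $k$-equivalence of $S$-modules is invertible.
By Proposition~\ref{prop:tower}, the maps \eqref{eq:zigzag} are quasi-isomorphisms.
In particular, each $\Phi_i$ has nonzero homology.
Let $v_i \ge 0$ be the largest integer $q$ such that every homology class of $\Phi_i$ is represented by a cycle in $\fo^q\Phi_i$.
We claim that
\begin{equation}\label{eq:v}
  v_{i-1} = v_i \ \text{ if $x_i$ is odd}, \qquad v_{i-1} \ge v_i + 1 \ \text{ if $x_i$ is even}.
\end{equation}

If $x_i$ is odd, the two dg-modules are isomorphic up to a shift.

Suppose that $x_i$ is cancelling.
By \eqref{eq:alpha}, the quasi-isomorphism from a shift of $\Phi_i$ to $\Phi_{i-1}$ is an $A$-linear map of graded modules, followed by multiplication by $dx_i$.
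The element $dx_i$ has odd degree, so it lies in $\fo$.
Hence the quasi-isomorphism sends $\fo^q\Phi_i$ into $\fo^{q+1}\Phi_{i-1}$.

Suppose that $x_i$ is surviving, of degree $n$.
From \eqref{eq:ses2} we obtain an exact sequence
\[
  0 \to \Phi_i \to W \to \Sigma^{-n}\Phi_{i-1} \to 0,
  \qquad W = \Hom_{A_i}\big(A, A_{i-1}(\!(x_i^{-1})\!)\big).
\]
Exterior algebras are self-dual.
So, up to a shift, the graded module underlying $W$ is $\Lambda \otimes_\Q V$, with
\[ V = \Hom_{P_i}\big(P,P_{i-1}(\!(x_i^{-1})\!)\big). \]
The element $x_i - p$ of Lemma~\ref{lem:graph} is a unit of $P_{i-1}(\!(x_i^{-1})\!)$.
Thus an element of $(s)$ acts bijectively on $V$, and $H_j(s;V) = 0$ for all $j$.
By Lemma~\ref{lem:filt}, a cycle $c \in \fo^q\Phi_i$ equals $de$ for some $e \in \fo^{q+1}W$.
The image of $e$ is a cycle in $\fo^{q+1}\Phi_{i-1}$, and the connecting isomorphism takes its class to the class of $c$.
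This completes the proof of \eqref{eq:v}.

It follows that $v_0 \ge a$.
On the other hand, the graded module underlying $\Phi_0 = \Hom_R(A,R)$ is a shift of $\Lambda \otimes_\Q V_0$, where $V_0 = \Hom_R(P,R)$ is free over $R$ in each degree.
The ideal $(s)$ contains $I$, so it contains a $V_0$-regular sequence of length $g$.
As $s$ has $b$ terms, we have $H_j(s;V_0) = 0$ for $j > b - g$.
By Lemma~\ref{lem:filt}, every cycle in $\fo^{b-g+1}\Phi_0$ is a boundary.
Hence $a \le v_0 \le b - g$.
\qed

\section{Quasi-complete intersections}

\subsection{An intermediate ring}

We keep the setting of \S\ref{ssec:setting}, with $S$ of any dimension.
Let $e$ be the number of cells of degree $1$, and let $r$ be the rank of $\lambda$ in degree $2$.
Order the cells of degree $2$ so that the first $r$ have linearly independent images under $\lambda$.
By \eqref{eq:lambda}, these $r$ cells are cancelling, and the other cells of degree $2$ are surviving.
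Put
\[ C := A_{e+r}. \]
Then $\pi_0C = S$.

\begin{prop}\label{prop:C}
The derived ring $C$ is bounded.
Its highest nonzero homotopy group lies in degree $t = e - r - g$ and is free of rank one over $S$.
\end{prop}

\begin{proof}
Let $M = K_R$.
Proposition~\ref{prop:tower}, applied to the whole presentation, shows that $\Hom_C(k,C \otimes_R M)$ is bounded above.
We can therefore apply it a second time, to $A_0 \subset \cdots \subset A_{e+r}$.
All the cells in this sequence are odd or cancelling, so the maps \eqref{eq:zigzag} compose to a $k$-equivalence
\[
  \Sigma^{r-e}\, C \otimes_R M \to \Hom_R(C,M).
\]
The source lies in $\Loc_C(k)$ by Lemma~\ref{lem:loc}.
The target is bounded above and has homotopy groups of finite length.
It is the colimit of its truncations $\tau_{\ge -j}$, so it also lies in $\Loc_C(k)$.
The map is therefore invertible.
Hence $C \otimes_R M$ is bounded, and so is $C$ by Lemma~\ref{lem:basic}(iii).

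Now apply Theorem~\ref{thm:local} to $C \to S$, with the presentation given by the remaining cells.
The sum of $w$ over all the cells is $-g$, and its sum over the first $e+r$ cells is $r-e$.
Thus $\Hom_C(S,C) \simeq \Sigma^tS$.
If $\pi_jC$ is the highest nonzero homotopy group of $C$, then that of $\Hom_C(S,C)$ is also $\pi_jC$, in degree $j$, because $S = \pi_0C$.
So $j = t$ and $\pi_tC \cong S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}

Write $\varepsilon_i(R) = \dim_k \pi_i\sL_{k/R}$.
For a minimal Cohen presentation $\widehat R = Q/J$, one has $\varepsilon_1(R) = \dim Q$ and $\varepsilon_2(R) = \mu(J)$.
The Auslander--Buchsbaum formula gives
\[
  \df(R) = \varepsilon_2(R) - \varepsilon_1(R) + \depth R,
\]
and likewise for $S$.
In the exact sequence
\begin{multline*}
  \pi_2(\sL_{S/R} \otimes_S k) \xrightarrow{\lambda} \pi_2\sL_{k/R} \to \pi_2\sL_{k/S} \\
  \to \pi_1(\sL_{S/R} \otimes_S k) \to \pi_1\sL_{k/R} \to \pi_1\sL_{k/S} \to 0,
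\end{multline*}
the first map has rank $r$ and the fourth term has dimension $e$.
Counting dimensions, we find
\[
  \df(S) - \df(R) = e - r - g = t .
\]
By Proposition~\ref{prop:C}, we have $t \ge 0$.

Suppose that $R \to S$ is a quasi-complete intersection.
By minimality, all the cells have degree $\le 2$.
Then $s$ consists of elements of $I$, so the points of $Z$ take arbitrary values on the even cells.
By Lemma~\ref{lem:unique}, no cell is surviving.
Hence $C = A \simeq S$ and $t = 0$.

It remains to show that $R \to S$ is a quasi-complete intersection whenever $t \le 1$.
If $t = 0$, then $C \simeq S$.
If $t = 1$, then $\pi_*C = S \oplus Sz$, with $Sz$ free on a class $z$ of degree $1$.
Attach a cell $x$ of degree $2$ with $dx = z$.
The spectral sequence used in the proof of Lemma~\ref{lem:N} shows that $C[x] \simeq S$.
In both cases $R \to S$ has a presentation by cells of degree $\le 2$, so $\sL_{S/R}$ has Tor-amplitude $\le 2$.
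\qed

\end{document}
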